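\documentclass[11pt,twoside]{amsart}

\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsfonts,amsthm,amsmath,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thms}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bn}{\mathbb{N}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\bq}{\mathbb{Q}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\M}{\mathcal{M}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Aff}{\mathrm{Aff}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
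\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Limits of special linear groups and Banach spaces]{Limits of special linear groups and Banach spaces without $\ell^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Carderi and Thom showed that the rank-completion of an inductive limit of finite special linear groups has no non-trivial continuous unitary representation, and asked about reflexive Banach spaces. We prove that it has no non-trivial continuous representation on any Banach space that does not contain $\ell^1$. The same holds for the unit group of every non-discrete irreducible continuous ring. In particular, not every Polish group is Rosenthal representable, which answers a question of Glasner and Megrelishvili. We also obtain abelian Polish groups on which all weakly almost periodic functions are constant.
\end{abstract}

\maketitle

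\tableofcontents

\section*{Introduction}

Let $F$ be a field. The normalized rank is compatible with the block-diagonal inclusions
\[F\subset \Mat_2(F)\subset \Mat_4(F)\subset\cdots\]
and defines a metric on their union. We write $M(F)$ for the completion. For $F=\ff_q$, the unit group $A(q)$ of this ring is a Polish group in which the finite groups $\SL_{2^n}(\ff_q)$ have dense union. The main theorem of Carderi and Thom \cite{CT} asserts, among other things, that $A(q)$ is \emph{exotic}: its strongly continuous unitary representations are all trivial. They asked whether $A(q)$ can be represented on a reflexive Banach space.

Exoticness has since been established for the unit group $\GL(R)$ of every ring $R$ in the following two classes, both of which contain all the rings $M(F)$.
\begin{enumerate}[(a)]
\item $R$ is a non-discrete irreducible continuous ring in the sense of von Neumann \cite{vN}, for instance the ring of operators affiliated with a II$_1$-factor. This case is due to Schneider and Thom \cite{ST}.
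\item $R$ is a \emph{Sylvester rank completion}. This means that $R$ is the Hausdorff completion, for the normalized rank, of a block-diagonal limit $\varinjlim \Mat_{n_k}(S)$, where $S$ is a unital ring with a Sylvester matrix rank function, $n_k$ divides $n_{k+1}$, and $n_k\to\infty$. This case is due to Jiang \cite{Jiang}, who also showed that the additive group of $R$ is exotic.
\end{enumerate}
In both cases $R$ has a rank function $\rho\colon R\to[0,1]$ and is complete for the metric $\rho(x-y)$, which we use to topologize $\GL(R)$ and $(R,+)$.

These results concern Hilbert spaces. Our aim is to replace Hilbert spaces by a much larger class. A \emph{representation} of a group $G$ on a Banach space $V$ is a homomorphism from $G$ to the group of bounded invertible operators on $V$; it need not be isometric or uniformly bounded. It is \emph{weakly continuous} if its matrix coefficients are continuous.

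\begin{thms}
Let $R$ be a ring as in {\rm (a)} or {\rm (b)}, for example $R=M(\ff_q)$, so that $\GL(R)=A(q)$. Then:
\begin{itemize}
\item every weakly continuous representation of $\GL(R)$ on a Banach space that contains no isomorphic copy of $\ell^1$ is trivial,
\item in case {\rm (a)}, every representation of $\GL(R)$ on a separable Banach space that contains no isomorphic copy of $\ell^1$ is trivial, with no assumption of continuity,
\item every weakly continuous representation of the abelian group $(R,+)$ on a reflexive Banach space is trivial.
\end{itemize}
\end{thms}

The first statement applies to reflexive spaces, so the question of Carderi and Thom has a negative answer. It also applies to $c_0$, to all Asplund spaces and to the James tree space. The space $\ell^1$ is the right obstruction, since $\GL(R)$ acts faithfully on a Banach space all of whose infinite-dimensional closed subspaces contain $\ell^1$, see Remark \ref{rem:sharp}.

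\subsection*{Rosenthal representability}

By the theorem of Rosenthal \cite{Ros}, and of Dor \cite{Dor} for complex scalars, a Banach space contains no copy of $\ell^1$ if and only if each of its bounded sequences has a weakly Cauchy subsequence. Such spaces are called \emph{Rosenthal spaces}. A topological group is \emph{Rosenthal representable} if it embeds into the group of linear isometries of one of them, with the strong operator topology. Glasner and Megrelishvili \cite{GM12} showed that Rosenthal spaces correspond to tame dynamical systems, in the same way as reflexive spaces correspond to weakly almost periodic ones.

Megrelishvili \cite{Meg01} proved that $\mathrm{Homeo}_+[0,1]$ has no non-trivial continuous isometric representation on a reflexive space. This group is nevertheless Rosenthal representable, and Glasner and Megrelishvili asked whether all Polish groups are \cite[Question 7.10]{GM13}. The closest result we know of is due to Ibarluc\'ia \cite{Iba}: on the isometry group of the Urysohn sphere, tame functions that are both left and right uniformly continuous are constant. Our theorem answers the question negatively, by a group with no non-trivial Rosenthal representation at all.

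Among abelian groups, Ferri and Galindo \cite{FG} showed that $(c_0,+)$ does not embed into the isometry group of a reflexive space; it does, of course, have many continuous characters. We are not aware of an earlier example of a non-trivial abelian Polish group with the property in the third statement of the theorem.

\subsection*{The method}

As in \cite{Jiang}, we work with integer matrices and pass to other rings at the end. The earlier proofs rest on character theory or on the spectral theorem, neither of which is available here. Instead we prove a Mautner phenomenon for the affine group of the inductive limit of the rings $\Mat_{2^n}(\bz)$: a functional on a Rosenthal space that is fixed by the linear part is also fixed by the translations (Theorem \ref{thm:mautner}). Applied once to rows and once to columns, it shows that a functional fixed by an arbitrarily small corner of the unit group is fixed by the whole group.

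The underlying principle is that, up to convex combinations, a Rosenthal space cannot detect whether two matrices commute, whereas the rank can. We use this twice. In Section \ref{sec:walk} we compare a walk driven by commuting coins, which visits about $\sqrt N$ positions in $N$ steps, with a walk driven by non-commuting coins, which spreads at linear speed. In Section \ref{sec:mautner} we use a $4\times4$ matrix whose rank detects a commutator.

\subsection*{Open problems}

Two questions are left open by our arguments.
\begin{itemize}
\item Does the additive group of $M(\ff_q)$ have a non-trivial continuous representation on a Rosenthal space, or on an Asplund space?
\item Is $\GL(M(\bq))$ amenable (see \cite{ST})? Proposition \ref{prop:fixed} allows us to bypass this question.
\end{itemize}

\section{Integer matrices and invariant functionals}

Consider the algebraic infinite tensor product
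\[\M:=\bigotimes_{i\in\bn}\Mat_2(\bz)=\varinjlim \Mat_{2^n}(\bz),\qquad \bn=\{1,2,\dots\},\]
with the normalized rank $\rk\colon\M\to[0,1]$, computed over $\bq$. Its unit group $\Gamma=\varinjlim\GL_{2^n}(\bz)$ carries the bi-invariant metric $\rk(g-h)$. The word \emph{invertible} always means invertible over $\bz$.

We call the elements of $\bn$ \emph{sites}. For $I\subset\bn$, let $\M_I$ be the unital subring generated by the tensor factors at the sites in $I$, and let $\Gamma_I$ be its unit group. We use three facts without further comment.
\begin{itemize}
\item If $I$ is infinite, then $\M_I\cong\M$ by a rank-preserving isomorphism.
\item If $I\cap J=\varnothing$, $x\in\M_I$ and $x'\in\M_J$, then $xx'=x'x$ and $\rk(xx')=\rk(x)\rk(x')$.
\item If $B$ consists of $k$ sites and $T=\bn\setminus B$, then $\M=\Mat_{2^k}(\M_T)$. We denote the matrix units of this decomposition by $E_{ij}\in\M_B$.
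\end{itemize}
We write $e_s$ and $f_s$ for the matrices $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$ at the site $s$. Note that $e_sf_s-f_se_s$ is invertible.

All Banach spaces are regarded as real spaces, which affects neither reflexivity nor the existence of weakly Cauchy subsequences. Given an isometric representation $\pi$ of a group $G$ on $V$, we let $G$ act on $V$ from the right and on $V^*$ from the left by
\[vg:=\pi(g^{-1})v,\qquad \pair{v}{gy}:=\pair{vg}{y}.\]
Both actions extend linearly to the group algebra, and convex combinations of group elements act as contractions.

\begin{lem}\label{lem:mazur}
Let $(v_i)$ be a bounded sequence in a Rosenthal space and let $\eps>0$. There are disjoint finite sets $I,J\subset\bn$ and probability vectors $(\lambda_i)_{i\in I}$ and $(\mu_j)_{j\in J}$ such that
\[\Big\|\sum_{i\in I}\lambda_iv_i-\sum_{j\in J}\mu_jv_j\Big\|<\eps.\]
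\end{lem}
\begin{proof}
If $(v_{i_k})$ is a weakly Cauchy subsequence, then $v_{i_{2k}}-v_{i_{2k+1}}\to0$ weakly. By Mazur's theorem, some convex combination of these differences has norm less than $\eps$.
\end{proof}

The next proposition is our substitute for amenability. It requires no continuity. It uses only that finite subsets of $\Gamma$ have many commuting conjugates, a property that is familiar from vanishing results in bounded cohomology, see for example \cite{FL}.

\begin{prop}\label{prop:fixed}
Consider an isometric representation of $\Gamma$ on a Rosenthal space $V$. Every non-empty, $\Gamma$-invariant, weak$^*$ compact convex set $K\subset V^*$ contains a $\Gamma$-fixed point.
\end{prop}
\begin{proof}
By compactness, it suffices to find a point fixed by a given finite set $S\subset\Gamma$ with $1\in S$. Choose a finite set $B$ with $S\subset\M_B$, and sets $B_1,B_2,\dots$ of the same size, disjoint from $B$ and from each other. Let $c_i\in\Gamma$ be a permutation matrix that exchanges the tensor factors in $B$ with those in $B_i$. For $s\in S$, put $s^{(i)}:=c_i^{-1}sc_i\in\M_{B_i}$.

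Fix $y_0\in K$. Let $\sigma=(\sigma_i)_{i\in\bn}$ be a sequence of independent, uniformly distributed elements of $S$, and let $m_n$ be the law of
\[\big(\sigma,\ \sigma_1^{(1)}\cdots\sigma_n^{(n)}y_0\big)\in S^\bn\times K.\]
Let $m$ be a cluster point of $(m_n)$ among the Radon probability measures on this compact space. Denote by $z_{i,s}\in K$ the barycenter of the second coordinate conditioned on $\sigma_i=s$, so that
\[\pair{v}{z_{i,s}}=|S|\int 1_{\{\sigma_i=s\}}\pair{v}{y}\,dm(\sigma,y),\qquad v\in V.\]
Since the factors $\sigma_j^{(j)}$ commute, we have for $n\geq i$
\[\int 1_{\{\sigma_i=s\}}\pair{v}{y}\,dm_n=\int 1_{\{\sigma_i=1\}}\pair{vs^{(i)}}{y}\,dm_n.\]
The integrands are continuous, so the same holds for $m$, that is, $z_{i,s}=s^{(i)}z_{i,1}$.

Put $y_i:=c_iz_{i,1}\in K$, and fix $v\in V$ and $s\in S$. Then $sy_i=c_iz_{i,s}$ and therefore
\[\pair{v}{sy_i-y_i}=|S|\int r_ih_i\,dm,\quad\text{where}\quad r_i:=1_{\{\sigma_i=s\}}-1_{\{\sigma_i=1\}},\quad h_i(\sigma,y):=\pair{vc_i}{y}.\]
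The functions $r_i$ are uniformly bounded and pairwise orthogonal, so they tend to zero weakly in $L^2(m)$. As $V$ is a Rosenthal space, every subsequence of $(h_i)$ has a further subsequence that converges pointwise, and hence in $L^2(m)$ by dominated convergence. It follows that $\pair{v}{sy_i-y_i}\to0$. Thus every weak$^*$ cluster point of $(y_i)$ is fixed by $S$.
\end{proof}

\section{Diffusive and ballistic walks}\label{sec:walk}

Let $\Aff:=\M\rtimes\Gamma$, where $\Gamma$ acts on the additive group $\M$ by left multiplication. We write $t(x)$ for the translation by $x\in\M$, so that $g\,t(x)=t(gx)\,g$. For an infinite set $T$ of sites, we identify $\Aff_T:=\M_T\rtimes\Gamma_T$ with $\Aff$.

\begin{dfn}
A \textbf{marked representation} $(V,y)$ of $\Aff$ consists of an isometric representation on a Rosenthal space $V$ and a $\Gamma$-fixed functional $y\in V^*$ with $\|y\|\leq1$, such that for every $v\in V$
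\[\omega_v(\delta):=\sup\{\|v\,t(x)-v\| \mid \rk(x)\leq\delta\}\longrightarrow0\quad\text{as }\delta\to0.\]
\end{dfn}

In a marked representation we have
\begin{equation}\label{eq:equiv}
g\,t(x)y=t(gx)y\qquad(g\in\Gamma,\ x\in\M).
\end{equation}
There are two ways of making new marked representations. First, if $T$ is infinite and $u\in\M$, then $t(x)g\mapsto t(xu)g$ is a homomorphism $\Aff_T\to\Aff$. Since $\rk(xu)\leq\rk(x)$, pulling back along it gives a marked representation of $\Aff_T$, which we denote by $(V,y)_{T,u}$. Second, a finite direct sum of marked representations is marked, if we use the sum norm on the space and hence the maximum norm on its dual.

The goal of this section is the following proposition.

\begin{prop}\label{prop:return}
For every marked representation $(V,y)$, the functional $y$ lies in the weak$^*$ closed convex hull of $\{t(x)y\mid x\in\M\text{ invertible}\}$.
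\end{prop}

\subsection{Coins}

A \emph{coin} is an idempotent $p\in\M$ of rank $1/2$. Two coins $p,q$ are \emph{linked} if $p+q-1$ is invertible. A sequence $\pp=(p_1,\dots,p_l)$ of coins in $\M_B$ is \emph{linked} if any two consecutive terms are linked. It is \emph{independent} if there are pairwise disjoint sets $B_1,\dots,B_l\subset B$ with $p_k\in\M_{B_k}$.

\begin{lem}\label{lem:link}
Let $B_1,\dots,B_r$ be pairwise disjoint finite sets of sites, where $r\geq1$, and let $s$ be a further site. Given coins $p_i\in\M_{B_i}$, there is a coin $q\in\M_{B_1\cup\dots\cup B_r\cup\{s\}}$ that is linked to every $p_i$.
\end{lem}
\begin{proof}
The image and the kernel of $p_i$ on $(\bz^2)^{\otimes B_i}$ are free abelian groups of the same rank. So this lattice has a basis of eigenvectors of $p_i$, together with an involution of the basis that exchanges the eigenvalues $0$ and $1$. The product of these involutions divides the tensor product basis into pairs $\{\xi,\bar\xi\}$, and each $p_i$ fixes one member of each pair and kills the other.

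After adding the site $s$, the lattice is the direct sum of the pieces $(\xi\otimes\bz^2)\oplus(\bar\xi\otimes\bz^2)$. On each piece, every $p_i$ has the block form $\diag(1,0)$ or $\diag(0,1)$. Define $q$ on each piece by
\[q:=\begin{pmatrix}\theta&\theta\\1-\theta&1-\theta\end{pmatrix},\qquad\text{where }\theta:=\begin{pmatrix}0&1\\1&1\end{pmatrix}.\]
This is an idempotent of rank $1/2$. The four blocks of $p_i+q-1$ lie in the commutative ring $\bz[\theta]$, and its determinant over this ring is $-\theta$ or $\theta-1$. Both are units, because $\theta(\theta-1)=1$.
\end{proof}

\subsection{The walk}

Let $N=2^n\geq2$ and $T:=\{n+2,n+3,\dots\}$, so that $\M=\Mat_{2N}(\M_T)$. We index rows and columns by $0,\dots,2N-1$, read modulo $2N$, with the first site as the leading binary digit. Thus the decomposition into four $N\times N$ blocks is the decomposition $\M=\Mat_2(\M_{\bn\setminus\{1\}})$, for every $N$.

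Let $U:=\sum_kE_{k+1,k}$ be the cyclic shift. For a coin $p\in\M_T$, put
\[g(p):=Up+U^{-1}(1-p).\]
This matrix is invertible, with inverse $g(1-p)$. For a sequence $\pp=(p_1,\dots,p_l)$ of coins in $\M_T$ with $l<N$, define
\begin{align*}
x(\pp)&:=\sum_{k=0}^l g(p_1)\cdots g(p_k)E_{0k}\in\M,\\
\gamma(\pp)&:=t(E_{00})\,g(p_1)\,t(E_{01})\cdots g(p_l)\,t(E_{0l})=t(x(\pp))\,g(p_1)\cdots g(p_l)\in\Aff.
\end{align*}
The $k$-th column of $x(\pp)$ is the $0$-th column of $g(p_1)\cdots g(p_k)$. We also need the matrix $\Phi:=1+\sum_{k=1}^{N-1}E_{k,-k}\in\Gamma$, which adds row $-k$ to row $k$.

The next lemma is an algebraic version of the well-known contrast between classical and quantum walks, see for example \cite{BCA}.

\begin{lem}\label{lem:walk}
Let $\pp$ be a sequence of $N-1$ coins in $\M_T$.
\begin{enumerate}[\rm (i)]
\item If $\pp$ is independent, then $\rk(x(\pp))\leq3/\sqrt N$.
\item If $\pp$ is linked, then $\Phi x(\pp)=\left(\begin{smallmatrix}a&0\\b&0\end{smallmatrix}\right)$, where the $N\times N$ block $a$ is invertible.
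\end{enumerate}
\end{lem}
\begin{proof}
(i) The coins have a common basis of eigenvectors in which all $2^{N-1}$ patterns of eigenvalues occur equally often. In this basis $x(\pp)$ is a direct sum of integer matrices of size $2N$. The summand belonging to a pattern is $\sum_{k<N}E_{s_k,k}$, where $s_0=0$ and $s_k-s_{k-1}$ is $1$ or $-1$ according to whether $p_k$ has eigenvalue $1$ or $0$. Its unnormalized rank is the number of distinct values of $s_k$, which is at most $2\max_k|s_k|+1$. For a uniformly random pattern, $(s_k)$ is a simple random walk, and Doob's $L^2$-inequality gives $\mathbb E\max_k|s_k|\leq2\sqrt N$. Hence $\rk(x(\pp))\leq(4\sqrt N+1)/(2N)\leq3/\sqrt N$.

(ii) Only the columns $0,\dots,N-1$ are non-zero, and column $k$ is supported in the rows $-k,\dots,k$. For $k\geq1$, its entries in the rows $k$ and $-k$ are $p_1\cdots p_k$ and $(1-p_1)\cdots(1-p_k)$. So $a$ is upper triangular over $\M_T$, with $a_{00}=1$ and
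\[a_{kk}=p_1\cdots p_k+(1-p_1)\cdots(1-p_k)=\prod_{j=1}^{k-1}\big(p_jp_{j+1}+(1-p_j)(1-p_{j+1})\big).\]
The $j$-th factor equals $(2p_j-1)(p_j+p_{j+1}-1)$, which is invertible.
\end{proof}

We now show that a Rosenthal space cannot separate the two kinds of walks.

\begin{lem}\label{lem:couple}
Consider an isometric representation of $\Aff$ on a Rosenthal space $V$. Let $v\in V$ and $1\leq l<N$. For every $\eps>0$ and every cofinite set $T'\subset T$, there are a finite set $B\subset T'$, a coin $q\in\M_B$ and vectors $w,w'\in V$ with $\|w-w'\|<\eps$, such that
\begin{itemize}
\item $w$ is a convex combination of vectors $v\gamma(\pp)$, with $\pp$ an independent sequence of length $l$ in $\M_B$,
\item $w'$ is a convex combination of vectors $v\gamma(\pp)$, with $\pp$ a linked sequence of length $l$ in $\M_B$ whose last term is $q$.
\end{itemize}
\end{lem}
\begin{proof}
For $l=1$, take any coin $q\in\M_{T'}$ and put $w=w'=v\gamma(q)$. Assume that the statement holds for some $l<N-1$. Applying it repeatedly with $\eps/2$, we obtain data $(B_i,q_i,w_i,w_i')$ for $i\in\bn$, where the sets $B_i\subset T'$ are pairwise disjoint. Lemma \ref{lem:mazur}, applied to $(w_i)$ with $\eps/2$, then gives disjoint finite sets $I,J$ and probability vectors $\lambda,\mu$ with
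\[\Big\|\sum_{i\in I}\lambda_iw_i-\sum_{j\in J}\mu_jw'_j\Big\|<\eps.\]
Choose a site $s\in T'$ outside $\bigcup_{i\in I\cup J}B_i$, and let $B:=\{s\}\cup\bigcup_{i\in I\cup J}B_i$. By Lemma \ref{lem:link}, there is a coin $q$, supported on $\{s\}\cup\bigcup_{j\in J}B_j$, that is linked to $q_j$ for all $j\in J$. Put
\[h:=g(q)\,t(E_{0,l+1}),\qquad w:=\sum_{i\in I}\lambda_iw_ih,\qquad w':=\sum_{j\in J}\mu_jw_j'h.\]
Then $\|w-w'\|<\eps$, and $\gamma(\pp)h=\gamma(\pp,q)$ for every $\pp$ of length $l$. If $\pp$ occurs in $w_i$ with $i\in I$, then $(\pp,q)$ is independent, because $q$ is supported outside $B_i$. If $\pp$ occurs in $w_j'$ with $j\in J$, then $(\pp,q)$ is linked, because $\pp$ ends in $q_j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:return}]
We first claim that for all $v\in V$ and $\eps>0$ there is a matrix $x=\left(\begin{smallmatrix}a&0\\b&0\end{smallmatrix}\right)$, with $a$ invertible, such that
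\begin{equation}\label{eq:half}
\pair{v}{t(x)y}>\pair{v}{y}-\eps.
\end{equation}
Choose $N$ with $\omega_v(3/\sqrt N)<\eps/2$, and apply Lemma \ref{lem:couple} to the vector $v\Phi$, with $l=N-1$ and $\eps/2$. Since $y$ is $\Gamma$-fixed,
\[\pair{v\Phi\gamma(\pp)}{y}=\pair{v}{t(\Phi x(\pp))y}.\]
Lemma \ref{lem:walk}(i) gives $\pair{w}{y}>\pair{v}{y}-\eps/2$, and therefore $\pair{w'}{y}>\pair{v}{y}-\eps$. So \eqref{eq:half} holds for $x=\Phi x(\pp)$ with some linked sequence $\pp$, and the claim follows from Lemma \ref{lem:walk}(ii).

Let $\tau:=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)\in\Gamma$. Applying the claim to $(V,y)_{\bn,\tau}$ and the vector $v\tau$, we see that \eqref{eq:half} can also be achieved by a matrix of the form $\tau\left(\begin{smallmatrix}a&0\\b&0\end{smallmatrix}\right)\tau=\left(\begin{smallmatrix}0&b\\0&a\end{smallmatrix}\right)$ with $a$ invertible.

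Now fix $v$ and $\eps$. Choose $x_1=\left(\begin{smallmatrix}a_1&0\\b_1&0\end{smallmatrix}\right)$ as in the claim, and put $g:=\left(\begin{smallmatrix}a_1&0\\b_1&1\end{smallmatrix}\right)\in\Gamma$. Then choose $x_2=\left(\begin{smallmatrix}0&b_2\\0&a_2\end{smallmatrix}\right)$, with $a_2$ invertible, that satisfies \eqref{eq:half} for the vector $v\,t(x_1)g$. The matrix
\[x:=x_1+gx_2=g\begin{pmatrix}1&b_2\\0&a_2\end{pmatrix}\]
is invertible, and
\[\pair{v}{t(x)y}=\pair{v\,t(x_1)g}{t(x_2)y}>\pair{v}{t(x_1)y}-\eps>\pair{v}{y}-2\eps.\]
As $v$ and $\eps$ were arbitrary, the Hahn--Banach theorem for the weak$^*$ topology completes the proof.
\end{proof}

\section{A Mautner phenomenon}\label{sec:mautner}

This section is devoted to the following theorem.

\begin{thm}\label{thm:mautner}
If $(V,y)$ is a marked representation, then $t(x)y=y$ for every $x\in\M$.
\end{thm}

In this section, a \emph{measure} is a finitely supported probability measure on $\M$. We write $t(\alpha):=\sum_x\alpha(x)t(x)$. We denote by $\alpha\beta$ the image of $\alpha\otimes\beta$ under ring multiplication, and by $\alpha u$ the image of $\alpha$ under $x\mapsto xu$.

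The first step turns the weak$^*$ approximation of Proposition \ref{prop:return} into an approximation in norm. The skew-symmetric matrix in its proof is the standard example for the difference between commutative and non-commutative rank, see \cite{FR}.

\begin{lem}\label{lem:gain}
Let $(V,y)$ be a marked representation and let $\eps>0$. There are a measure $\alpha$ on the invertible matrices and a measure $\beta$ on the matrices of rank at most $3/4$, such that $\|t(\alpha)y-t(\beta)y\|\leq\eps$.
\end{lem}
\begin{proof}
Write $\M=\Mat_4(\M_T)$ with $T=\{3,4,\dots\}$, and put $u:=E_{23}-E_{32}$. For $a,b\in\M_T$, let
\[X(a,b):=\begin{pmatrix}0&1&a&0\\-1&0&b&0\\-a&-b&0&0\\0&0&0&1\end{pmatrix}=X(a,0)+bu.\]
The Schur complement of the upper left $2\times2$ block is $\diag(ba-ab,1)$. Thus $X(a,b)$ is invertible if $ba-ab$ is, and it has rank $3/4$ if $ab=ba$.

Suppose that the lemma fails for $\eps$. We construct recursively pairwise disjoint finite sets $B_i\subset T$, measures $\nu_i$ on $\M_{B_i}$, unit vectors $v_i\in V$ and real numbers $c_i$. With the commuting contractions $P_i:=t(\nu_iu)$ and $P_J:=\prod_{j\in J}P_j$, they will satisfy, for all $J\subset\{1,\dots,i-1\}$,
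\begin{gather}
|\pair{v_k}{P_J(P_iy-y)}|\leq2^{-i-1}\eps\qquad\text{for all }k<i,\label{eq:tail}\\
\pair{v_i}{P_Jy}\leq c_i\qquad\text{and}\qquad\pair{v_i}{P_JP_iy}\geq c_i+\eps.\label{eq:sep}
\end{gather}

At stage $i$, let $B:=B_1\cup\dots\cup B_{i-1}$, pick a site $s\in T\setminus B$ and put $T':=T\setminus(B\cup\{s\})$. Condition \eqref{eq:tail} requires $P_iy$ to lie in a certain weak$^*$ neighbourhood of $y$. By Proposition \ref{prop:return}, applied to $(V,y)_{T',e_su}$, it is satisfied by a measure $\nu_i$ supported on $\{xe_s\mid x\in\Gamma_{T'}\}$. Choose a finite set $B_i\subset T\setminus B$ with $\supp\nu_i\subset\M_{B_i}$.

Let $C$ be the convex hull of the finitely many functionals $P_Jy$ with $J\subset\{1,\dots,i-1\}$. Every element of $C$ has the form $t(\kappa u)y$ for a measure $\kappa$ on $\M_B$. For $b\in\M_B$ and $x\in\Gamma_{T'}$, we have
\[bf_s-f_sb=0\qquad\text{and}\qquad(b+xe_s)f_s-f_s(b+xe_s)=x(e_sf_s-f_se_s).\]
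So $X(f_s,b)$ has rank $3/4$, while $X(f_s,b+xe_s)$ is invertible. Hence the isometry $t(X(f_s,0))$ maps the elements of $C$ to functionals $t(\beta)y$, and those of $P_iC$ to functionals $t(\alpha)y$, with $\beta$ and $\alpha$ supported as in the statement. By our assumption, the compact convex set $P_iC-C$ does not meet the closed ball of radius $\eps$. Separating these two weak$^*$ compact convex sets, we find a unit vector $v_i$ whose values on $P_iC-C$ exceed $\eps$. Then \eqref{eq:sep} holds with $c_i:=\max_{z\in C}\pair{v_i}{z}$. This completes the construction.

For every finite set $J\subset\bn$ and every $k$, adding the elements of $J$ larger than $k$ in increasing order and using \eqref{eq:tail} gives
\[|\pair{v_k}{P_Jy}-\pair{v_k}{P_{J\cap\{1,\dots,k\}}y}|\leq\eps/4.\]
Together with \eqref{eq:sep}, this shows that $\pair{v_k}{P_Iy-P_Jy}\geq\eps/2$ whenever $I,J$ are finite and $k\in I\setminus J$. Now let $I,J$ be disjoint, and let $w$ and $w'$ be convex combinations of $(v_i)_{i\in I}$ and of $(v_j)_{j\in J}$. Then
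\[2\|w-w'\|\geq\pair{w-w'}{P_Iy-P_Jy}\geq\eps,\]
which contradicts Lemma \ref{lem:mazur}.
\end{proof}

Since the estimate is in norm, it can be iterated.

\begin{lem}\label{lem:iterate}
For every $n\geq1$, Lemma \ref{lem:gain} holds with $(3/4)^n$ in place of $3/4$.
\end{lem}
\begin{proof}
Suppose that $\alpha,\beta$ satisfy the statement for $n$ and $\eps/2$. They are supported in $\M_B$ for some finite set $B$; put $T:=\bn\setminus B$. Apply Lemma \ref{lem:gain} to the direct sum of the marked representations $(V,y)_{T,u}$ with $u\in\supp\beta$. We get a measure $\alpha'$ on $\Gamma_T$ and a measure $\beta'$ on the elements of $\M_T$ of rank at most $3/4$, such that $\|t(\alpha'u)y-t(\beta'u)y\|\leq\eps/2$ for all $u\in\supp\beta$. Averaging over $u$ gives
\[\|t(\alpha'\beta)y-t(\beta'\beta)y\|\leq\eps/2.\]
Moreover, by \eqref{eq:equiv},
\[\|t(\alpha'\alpha)y-t(\alpha'\beta)y\|=\Big\|\sum_{g}\alpha'(g)\,g\big(t(\alpha)y-t(\beta)y\big)\Big\|\leq\eps/2.\]
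The measure $\alpha'\alpha$ is supported on invertible matrices. Since $T\cap B=\varnothing$, the measure $\beta'\beta$ is supported on matrices of rank at most $(3/4)^{n+1}$. So these two measures satisfy the statement for $n+1$ and $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mautner}]
Write $\M=\Mat_2(\M_T)$ with $T=\{2,3,\dots\}$. It suffices to prove $t(h)y=y$ for $h=zE_{ij}$, where $z\in\M_T$ and $i,j\in\{1,2\}$. Let $k\in\{1,2\}$ be the index different from $i$, and let $\eps>0$. By Lemma \ref{lem:iterate}, applied to $(V,y)_{T,E_{kj}}$, there are a measure $\alpha$ on $\Gamma_T$ and a measure $\beta$ on the elements of $\M_T$ of rank at most $\eps$, such that
\[\|t(\alpha E_{kj})y-t(\beta E_{kj})y\|\leq\eps.\]
The additive group $\M_T$ is abelian, so it has a non-empty finite subset $D$ with $|D\,\triangle\,(D+zx^{-1})|\leq\eps|D|$ for all $x\in\supp\alpha$. Let $Q$ be the average, in the group algebra, of the elements $1+wE_{ik}\in\Gamma$ with $w\in D$. Put $y_\alpha:=Q\,t(\alpha E_{kj})y$ and $y_\beta:=Q\,t(\beta E_{kj})y$, so that $\|y_\alpha-y_\beta\|\leq\eps$. By \eqref{eq:equiv},
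\[y_\alpha=\frac1{|D|}\sum_{x}\sum_{w\in D}\alpha(x)\,t(xE_{kj}+wxE_{ij})y.\]
Applying $t(h)$ replaces $w$ by $w+zx^{-1}$. Hence $\|t(h)y_\alpha-y_\alpha\|\leq\eps$, and so $\|t(h)y_\beta-y_\beta\|\leq3\eps$.

Again by \eqref{eq:equiv}, $y_\beta$ is a convex combination of functionals $t(x)y$ with $\rk(x)\leq\eps$. For $v\in V$ and $v':=v\,t(h)-v$, we conclude that
\[|\pair{v}{t(h)y-y}|=|\pair{v'}{y}|\leq|\pair{v'}{y_\beta}|+\omega_{v'}(\eps)\leq3\eps\|v\|+\omega_{v'}(\eps).\]
The right-hand side tends to zero with $\eps$.
\end{proof}

\section{No non-trivial Rosenthal representations}\label{sec:main}

\subsection{The integral group}

\begin{thm}\label{thm:gamma}
Every strongly continuous isometric representation of $\Gamma$ on a Rosenthal space $V$ is trivial.
\end{thm}
\begin{proof}
Fix $y_0\in V^*$ with $\|y_0\|\leq1$. Let $n\geq2$ be a power of two, write $\M=\Mat_n(\M_T)$, and consider the corner
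\[L_n:=\{\diag(g,1,\dots,1)\mid g\in\Gamma_T\}\cong\Gamma.\]
By Proposition \ref{prop:fixed}, the weak$^*$ closed convex hull of $L_ny_0$ contains an $L_n$-fixed functional $y_n$.

For $j\neq1$, the homomorphism
\[\Aff_T\to\Gamma,\qquad t(x)g\mapsto(1+xE_{1j})\diag(g,1,\dots,1),\]
makes $(V,y_n)$ a marked representation. By Theorem \ref{thm:mautner}, $y_n$ is fixed by $1+xE_{1j}$ for all $x\in\M_T$. The inverse transpose is an isometric automorphism of $\Gamma$ that preserves $L_n$. Composing with it, we find in the same way that $y_n$ is fixed by all $1+xE_{j1}$.

These matrices and $L_n$ generate $\Gamma$. Indeed, inside $\GL_{nm}(\bz)=\GL_n(\Mat_m(\bz))$, for $m$ a power of two, they include every elementary matrix with exactly one of its two indices in the first block. The remaining elementary matrices are commutators of these, and $L_n\cap\GL_{nm}(\bz)$ contains a matrix of determinant $-1$. Hence $y_n$ is $\Gamma$-fixed.

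Finally, $L_n$ lies in the closed ball of radius $1/n$ around the identity. So for every $v\in V$,
\[|\pair{v}{y_n-y_0}|\leq\sup_{g\in L_n}\|vg-v\|\longrightarrow0.\]
Thus $y_0$ is a weak$^*$ limit of $\Gamma$-fixed functionals and is itself fixed. As $y_0$ was arbitrary, the representation is trivial.
\end{proof}

\subsection{General rings}

To remove the assumptions of isometry and strong continuity, we use a standard argument. Call a topological group $G$ \emph{bounded} if for every identity neighbourhood $W$ there is $k$ with $G=W^k$. This property passes to continuous images, and from a dense subgroup to the ambient group.

\begin{lem}\label{lem:bounded}
The groups $\Gamma$ and $(\M,+)$ are bounded. Every weakly continuous representation of a bounded Polish group is strongly continuous, and isometric for an equivalent norm.
\end{lem}
\begin{proof}
For $(\M,+)$, write a matrix as the sum of its block rows. For $\Gamma$, we show by induction that every $g\in\GL_m(\bz)$ is a product of $m$ invertible matrices, each differing from $1$ by a matrix of unnormalized rank at most $3$. This is clear for $m\leq2$. In general, the last basis vector $\xi$ and its image $g\xi$ are primitive vectors in a direct summand of $\bz^m$ of rank two. So $hg\xi=\xi$ for some $h\in\GL_m(\bz)$ with $h-1$ of rank at most two. Then $hg=h'\diag(g',1)$, where $h'-1$ has rank at most one and $g'\in\GL_{m-1}(\bz)$, which gives the induction step. If $k\leq m$ are powers of two, we may group the factors to write $g$ as a product of $k$ elements within distance $3/k$ of the identity.

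Now let $\pi$ be a weakly continuous representation of a bounded Polish group $H$. By the uniform boundedness principle, $\|\pi(h_n)\|$ is bounded whenever $h_n\to1$. So $\pi$ is bounded on an identity neighbourhood, and hence on $H$. We may therefore pass to the equivalent invariant norm $\sup_h\|\pi(h)v\|$. The closed linear span of an orbit $\pi(H)v$ is weakly separable, hence separable. Cover it by countably many closed balls of radius $\eps$. Their preimages under $h\mapsto\pi(h)v$ are closed, so by Baire's theorem one of them contains a non-empty open set $O$. Then $\|\pi(h)v-v\|\leq2\eps$ for all $h\in O^{-1}O$.
\end{proof}

From now on, $R$ is a ring as in (a) or (b). Its rank function $\rho$ is subadditive, is additive on orthogonal idempotents, and satisfies $\rho(xx')\leq\min\{\rho(x),\rho(x')\}$. Let $\mathcal H$ be the set of ring homomorphisms $\iota\colon\M\to R$, not necessarily unital.

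\begin{lem}\label{lem:transfer}
The following statements hold.
\begin{enumerate}[\rm (i)]
\item We have $\rho(\iota(x))\leq\rk(x)$ for all $\iota\in\mathcal H$ and $x\in\M$.
\item The unit of $R$ lies in the closure of $\{\iota(1)\mid\iota\in\mathcal H\}$.
\item A closed normal subgroup of $\GL(R)$ that contains $1+\iota(e_1)$ for all $\iota\in\mathcal H$ is equal to $\GL(R)$.
\end{enumerate}
\end{lem}
\begin{proof}
The diagonal matrix units of $\Mat_{2^n}(\bz)$ are mapped to orthogonal idempotents of equal rank, so $\rho(\iota(E_{11}))\leq2^{-n}$. By the Smith normal form, an integer matrix of unnormalized rank $r$ is a sum of $r$ matrices $aE_{11}b$. This proves (i).

In case (a), there is a unital embedding of $M(F)$ into $R$, where $F$ is the center of $R$, see \cite[Section 3]{ST}. So $\mathcal H$ contains a unital homomorphism $\iota$, which proves (ii). The element $1+\iota(e_1)$ does not commute with $1+\iota(f_1)$. The group $\GL(R)$ is simple modulo its center \cite[Theorem 1.1]{Sch} and perfect \cite[Corollary 1.2]{BS}, so it has no proper non-central normal subgroup. This proves (iii).

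In case (b), choose a subsequence $(m_j)$ of $(n_k)$ such that the numbers $r_1:=m_1$ and $r_j:=m_j/m_{j-1}$ satisfy $r_j\geq3$ and $\eta:=\sum_{j\geq2}1/r_j<\infty$. The decompositions $\Mat_{m_j}(\bz)=\bigotimes_{i\leq j}\Mat_{r_i}(\bz)$ give commuting unital images of the rings $\Mat_{r_j}(\bz)$ in $R$. Let $\psi_1\colon\Mat_2(\bz)\to\Mat_{r_1}(\bz)$ be any ring homomorphism. For $j\geq2$, let $\psi_j(a)\in\Mat_{r_j}(\bz)$ be $\diag(a,\dots,a)$ or $\diag(a,\dots,a,0)$, according to the parity of $r_j$. Since $\rho(1-\psi_j(1))\leq1/r_j$ and $R$ is complete, the formula
\[\iota(a_1\otimes a_2\otimes\cdots):=\lim_{n\to\infty}\psi_1(a_1)\cdots\psi_n(a_n),\]
where almost all $a_j$ equal $1$, defines an element of $\mathcal H$. It satisfies $\rho(\iota(a)-\psi_1(a))\leq\eta$ for $a\in\M_{\{1\}}$, and $\eta$ can be made arbitrarily small for given $m_1$.

Taking $m_1$ large and $\psi_1$ of the same form as the other $\psi_j$ proves (ii). Taking for $\psi_1$ the inclusion of a $2\times2$ corner shows that a subgroup as in (iii) contains the images of the matrices $1+E_{ij}\in\Mat_{m_1}(S)$ with $i\neq j$. Being normal, it contains the images of the commutators $[1+E_{ij},1+sE_{jl}]=1+sE_{il}$, for $s\in S$ and distinct $i,j,l$. Here $m_1$ can be any sufficiently large $n_k$. By the main theorem of \cite{Jiang}, the images of the elementary subgroups of $\GL_{n_k}(S)$ form an increasing sequence with dense union in $\GL(R)$. This proves (iii).
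\end{proof}

\begin{proof}[Proof of the first two statements of the main theorem]
Let $\pi$ be a weakly continuous representation of $\GL(R)$ on a Rosenthal space. Its kernel is a closed normal subgroup. For $\iota\in\mathcal H$, the map $g\mapsto1+\iota(g-1)$ is a homomorphism $\Gamma\to\GL(R)$, and it is continuous by Lemma \ref{lem:transfer}(i). The group $\GL(R)$ is complete, because $R$ is complete and $\rho(g^{-1}-h^{-1})=\rho(g-h)$. So the closure of the image of $\Gamma$ is a bounded Polish group. By Lemma \ref{lem:bounded} and Theorem \ref{thm:gamma}, $\pi$ is trivial on this image, and in particular on $1+\iota(e_1)$. By Lemma \ref{lem:transfer}(iii), $\pi$ is trivial.

Now let $R$ be as in (a), and let $\pi$ be an arbitrary representation on a separable Rosenthal space $V$. By Schneider's theorem \cite{Sch}, $\GL(R)$ has uncountable strong cofinality: if it is the union of an increasing sequence of sets $W_n$, then $\GL(R)=W_n^m$ for some $m$ and $n$. With $W_n=\{g\mid\|\pi(g)\|\leq n\}$, this shows that $\pi$ is uniformly bounded, so we may assume that it is isometric. The isometry group of $V$ is separable in the strong operator topology. By a theorem of Bernard and Schneider \cite[Theorem 1.3]{BS}, every homomorphism from $\GL(R)$ to a separable topological group is continuous. Hence the first statement applies.
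\end{proof}

\subsection{Tame actions}

Let a topological group $G$ act continuously on a compact Hausdorff space $X$. A function $f\in C(X)$ is \emph{tame} if its orbit contains no sequence equivalent to the standard basis of $\ell^1$, and the action is \emph{tame} if every $f\in C(X)$ is. Glasner and Megrelishvili \cite{GM12} proved that a tame function has the form $f(x)=\pair{v}{\varphi(x)}$, where $v$ is a vector in a strongly continuous isometric representation of $G$ on a Rosenthal space $V$ and $\varphi\colon X\to V^*$ is equivariant.

\begin{cor}
Every tame action of $\GL(R)$ on a compact Hausdorff space is trivial. In a strongly continuous isometric representation of $\GL(R)$ on an arbitrary Banach space, the orbit of each non-fixed vector contains a sequence equivalent to the standard basis of $\ell^1$.
\end{cor}
\begin{proof}
By the result just quoted and the main theorem, every tame function on a compact $\GL(R)$-space is invariant. This gives the first claim. For the second, regard a vector as a continuous function on the dual unit ball with its weak$^*$ topology.
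\end{proof}

\begin{rem}\label{rem:sharp}
Left translation gives a faithful, strongly continuous, isometric representation of $\GL(R)$ on the Lipschitz-free space over $\GL(R)$ with the metric $\rho(g-h)^{1/2}$. By a theorem of Kalton \cite{Kal}, the free space over the square root of any metric has the Schur property, so each of its infinite-dimensional closed subspaces contains $\ell^1$. The first statement of the main theorem therefore becomes false if $\ell^1$ is replaced by any infinite-dimensional Banach space that does not itself contain $\ell^1$.
\end{rem}

\section{The additive group}

It remains to prove the third statement of the main theorem. The proof is independent of Sections \ref{sec:walk} and \ref{sec:mautner}. It rests on an exchange of limits, in the spirit of Grothendieck's criterion for weak compactness \cite{Gro}.

\begin{thm}\label{thm:additive}
Every strongly continuous isometric representation $\pi$ of $(\M,+)$ on a reflexive Banach space $V$ is trivial.
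\end{thm}
\begin{proof}
Let $H$ be a subgroup of $\M$. By the mean ergodic theorem \cite{Ebe}, the averages of $\pi$ over a F\o lner sequence of $H$ converge strongly to a projection $P_H$ onto the space of $H$-fixed vectors. These projections are contractions, they commute with $\pi$ and with each other, and $P_HP_K=P_{H+K}$. For $u\in\M$, let $P(u)$ be the projection belonging to the left ideal $\M u$. Then
\begin{equation}\label{eq:proj}
\|P(u)v-v\|\leq\sup\{\|\pi(x)v-v\|\mid\rk(x)\leq\rk(u)\}.
\end{equation}

We claim that $P(u)$ lies in the weak operator closure of $\{P(u')\mid\rk(u')\leq\frac34\rk(u)\}$. Choose a finite set $B$ with $u\in\M_B$. Use two further sites to form $4\times4$ matrices, and let $T=\{s_1,s_2,\dots\}$ be the set of remaining sites. For $a,b\in\M_T$, define elements of $\M_{\bn\setminus B}=\Mat_4(\M_T)$ by
\[Y(a):=\begin{pmatrix}1&a&0&0\\0&0&1&a\\0&0&0&0\\0&0&0&0\end{pmatrix},\qquad Z(b):=\begin{pmatrix}0&0&0&0\\0&0&0&0\\1&0&b&0\\0&1&0&b\end{pmatrix}.\]
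They occupy different rows, so $\M Y(a)u+\M Z(b)u=\M(Y(a)+Z(b))u$. The rows $r_1,\dots,r_4$ of $Y(a)+Z(b)$ satisfy
\[r_3-r_1+ar_4-br_2=(0,0,0,ab-ba).\]
Hence $Y(a)+Z(b)$ is invertible if $ab-ba$ is, and it has rank $3/4$ if $ab=ba$.

Take $a_i:=e_{s_i}$ and $b_j:=f_{s_1}+\dots+f_{s_j}$. Their commutator is invertible for $i\leq j$ and zero for $i>j$. So the operators $A_i:=P(Y(a_i)u)$ and $C_j:=P(Z(b_j)u)$ satisfy
\[A_iC_j=P(u)\quad\text{for }i\leq j,\qquad A_iC_j=P(u_{ij})\quad\text{for }i>j,\]
where $\rk(u_{ij})=\frac34\rk(u)$. Since $V$ is reflexive, the sequences $(A_i)$ and $(C_j)$ have weak operator limits $A$ and $C$ along a free ultrafilter. Multiplication is separately continuous, so
\[P(u)=\lim_i\lim_jA_iC_j=AC=\lim_j\lim_iA_iC_j=\lim_j\lim_iP(u_{ij}).\]
This proves the claim.

By induction, $P(1)$ lies in the weak operator closure of $\{P(u)\mid\rk(u)\leq(3/4)^n\}$ for every $n$. Now \eqref{eq:proj} and the weak lower semicontinuity of the norm give $P(1)v=v$ for all $v\in V$. So every vector is fixed.
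\end{proof}

\begin{proof}[Proof of the third statement of the main theorem]
Let $\pi$ be a weakly continuous representation of $(R,+)$ on a reflexive space, and let $r\in R$. For $\iota\in\mathcal H$, the map $x\mapsto\iota(x)r$ is a continuous additive homomorphism $\M\to R$, and the closure of its image is a bounded Polish group. By Lemma \ref{lem:bounded} and Theorem \ref{thm:additive}, $\iota(1)r$ lies in the kernel of $\pi$. The kernel is closed, so it contains $r$ by Lemma \ref{lem:transfer}(ii).
\end{proof}

Every continuous weakly almost periodic function on a topological group is a matrix coefficient of a strongly continuous isometric representation on a reflexive space \cite{Meg03}. The main theorem therefore has the following consequence.

\begin{cor}
All continuous weakly almost periodic functions on $\GL(R)$ and on $(R,+)$ are constant. This applies in particular to $A(q)$, and to the additive group of $M(\ff_2)$, which is an abelian Polish group of exponent two.
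\end{cor}

\end{document}
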